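\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\la}{\lambda}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\bT}{\mathbf T}
\newcommand{\Hex}{\mathbb H}

\begin{document}
\title{\bf Exponential Decay And Crystalline Order In The Fully Packed
Loop Model For Every $n>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every loop weight $n>2$ the fully packed loop model on the
hexagonal lattice, with periodic boundary conditions, has exponentially
decaying loop diameters and splits into three periodic Gibbs measures. Such
behaviour was known only for large $n$. The proof normalizes the transfer matrix
by inverting the Askey-Wilson difference operator and then bounds its
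eigenvalues by a Riemann mapping function. We also find the exact law of the
number of loops around a face.
\end{abstract}

\bigskip
{\bf Running title}: Fully Packed Loops

\section{Introduction.}
The loop $O(n)$ model goes back to a 1981 paper of Domany, Mukamel, Nienhuis
and Schwimmer \cite{DMNS}. A configuration is a collection of disjoint loops on
the hexagonal lattice $\Hex$, with weight $n^{\#\rm loops}x^{\#\rm edges}$. When
$x=\infty$ every vertex is visited, and one speaks of the fully packed loop
model. Bethe ansatz and Coulomb gas calculations \cite{Ba1}, \cite{Re},
\cite{BSY}, \cite{KGN} predict that this model is critical for $n\le2$. For
every $n>2$ it should have a finite correlation length, and its loops should
prefer one of the three sublattices of faces. This is the case $x=\infty$ of the
conjectured phase diagram for $n>2$, \cite{GBW}, \cite{PeS}. Duminil-Copin,
Peled, Samotij and Spinka \cite{DPSS} proved exponential decay and ordering for
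sufficiently large $n$, and to our knowledge the remaining values have stayed
open. We shall treat all $n>2$.

Identify the faces of $\Hex$ with the points $j+me^{i\pi/3}$,
$j,m\in\mathbb Z$, and call $j-m \bmod 3$ the type of the face. The vertices of
$\Hex$ are the up and down triangles of this triangular lattice, and one third
of the edges of $\Hex$ are vertical. Consider a probability measure on fully
packed configurations with only finite loops. It is a Gibbs measure if, given
the configuration off any finite set of edges, each admissible completion has
probability proportional to $n^k$, where $k$ counts the loops through the
endpoints of those edges.

Frozen configurations of parallel infinite paths exist for every $n$, so a
boundary condition has to be chosen. We take the periodic one produced by
Baxter's colouring representation \cite{Ba1}.

\medskip\noindent
{\bf Definition 1.1}. Let $L$ and $M$ be multiples of $3$. On the torus with
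periods $L$ and $Me^{i\pi/3}$, give a fully packed configuration with $k$
contractible and $k'$ non-contractible loops a probability proportional to
$n^k2^{k'}$. A {\it torus state} is a weak limit point of these measures as
$M\to\infty$ and then $L\to\infty$.
\medskip

The difficulty is that Peierls arguments require $n$ to be large, and no
positive association is known for this model. We use instead commuting transfer
matrices, whose normalization involves an operator studied by Brown
and Ismail \cite{BI}. The numerator of the Askey-Wilson operator,
\[
(\delta_p g)(z)=g(p^{1/2}z)-g(p^{-1/2}z),\qquad 0<p<1, \tag{1.1}
\]
multiplies $z^m$ by $p^{m/2}-p^{-m/2}$. They inverted it by dividing Fourier
coefficients by these numbers. The result is analytic in an annulus, which is an
ellipse in the variable $(z+1/z)/2$, and they related the kernel of the inverse
to the conformal map of this ellipse onto the disc. For us the annulus is the
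domain of a spectral parameter. The inverse of $\delta_p$ supplies the size of
the largest eigenvalue of the transfer matrix, and a conformal map onto the disc
bounds the others.

In Section 2 we collect the algebraic properties of the transfer matrix, and in
Section 3 we prove that it has a spectral gap. Section 4 contains the main
results, Theorems 4.4 and 4.5. They state that for every $n>2$ every torus state
$\nu$ has only finite loops, satisfies
\[
\nu(\mbox{a loop of diameter at least $k$ borders or surrounds a given face})
\le Ce^{-ck}, \tag{1.2}
\]
and is the average of three mutually singular Gibbs measures which are
translates of each other. Related work and the scope of the results are
discussed in Section 5. In Section 6 we evaluate the law of the number of loops
around a face in each of the three measures.

\section{The Transfer Matrix.}
Throughout, $L$ is a multiple of $3$ and
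\[
n=2\cosh\la,\qquad q=e^{-2\la},\qquad \la>0 .
\]
A colouring labels the edges of $\Hex$ by $\mathbb Z/3$ so that the three edges
at each vertex differ. Put $\chi(y)=1$ if the colours $0,1,2$ run
counterclockwise around an up vertex $y$, or clockwise around a down vertex $y$.
Otherwise put $\chi(y)=-1$. The weight of a colouring is
$\exp(\frac{\la}{6}\sum_y\chi(y))$.

The edges whose colour is not $a$ form the {\it $a$-loops}. On them, direct the
edges of colour $a+1$ from the up vertex to the down vertex, and those of colour
$a+2$ the other way. An $a$-loop then turns left exactly where $\chi=1$, and
interchanging its two colours reverses it. On a torus it contributes $e^{\la}$
if it is counterclockwise, $e^{-\la}$ if it is clockwise, and $1$ if it is not
contractible. So the undirected $0$-loops have the law in Definition 1.1. Given
them, the contractible ones are independently counterclockwise with probability
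$e^\la/n$. The weight is invariant under cyclic permutations of the colours, so
the same holds for the $1$-loops and the $2$-loops.

Call the vertical edge between the faces $s-1+me^{i\pi/3}$ and $s+me^{i\pi/3}$
site $s$ of line $m$. The transfer matrix $\bT$ acts on
$(\mathbb C^3)^{\otimes L}$. Its entry $\langle\sigma'|\bT\ket{\sigma}$ is the
total weight of the row of vertices between a line coloured $\sigma$ and the
next line, coloured $\sigma'$. Set $\epsilon(a,a\pm1)=\pm1$ and define $R(u)$ on
$\mathbb C^3\otimes\mathbb C^3$ by
\[
\begin{aligned}
R(u)\ket{aa}&=\sinh(\la-u)\ket{aa},\\
R(u)\ket{ab}&=e^{\epsilon(a,b)u/3}\sinh\la\,\ket{ab}+\sinh u\,\ket{ba},
\qquad a\ne b .
\end{aligned} \tag{2.1}
\]
This is the Perk-Schultz solution \cite{PS}, \cite{Ji} of the Yang-Baxter
equation
\[
R_{12}(u)R_{23}(u+v)R_{12}(v)=R_{23}(v)R_{12}(u+v)R_{23}(u). \tag{2.2}
\]
To compare conventions, let $\Gamma\ket a=e^{-2a/3}\ket a$, $U\ket{aa}=0$ and
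$U\ket{ab}=e^{\la\,{\rm sgn}(b-a)}\ket{ab}+\ket{ba}$ for $a\neq b$ in
$\{0,1,2\}$. Then
$R(u)=(1\otimes\Gamma^u)(\sinh(\la-u)+U\sinh u)(\Gamma^{-u}\otimes1)$, and (2.2)
follows from the Hecke relations $U^2=nU$,
$U_{12}U_{23}U_{12}-U_{12}=U_{23}U_{12}U_{23}-U_{23}$.

With $\alpha_{L+1}=\alpha_1$, define
\[
\langle\sigma'|t(u)\ket\sigma=\sum_{\alpha_1,\dots,\alpha_L}\ \prod_{s=1}^L
\langle\sigma'_s\,\alpha_{s+1}|R(u)\ket{\alpha_s\,\sigma_s}. \tag{2.3}
\]
Put $w_a=e^{\la/6}\ket{a+1,a+2}+e^{-\la/6}\ket{a+2,a+1}$. Then
$R(\la)/\sinh\la=\sum_aw_aw_a^*$, which is the weight of an up vertex and a down
vertex joined by an edge, summed over the colour $a$ of that edge. Hence
\[
t(\la)=\sinh^L\!\la\;\bT,\qquad t(0)=\sinh^L\!\la\;S,\qquad
t(u+i\pi)=(-1)^Lt(u), \tag{2.4}
\]
where $S$ moves site $s$ to site $s+1$. The last relation holds because the
$s$th factor in (2.3) is multiplied by $-e^{2\pi i(\alpha_s-\alpha_{s+1})/3}$.
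The matrices $t(u)$ conserve the number of sites of each colour. We call the
sector in which these three numbers are equal {\it neutral}, and the other
sectors {\it charged}.

Let $P$ be the flip on $\mathbb C^3\otimes\mathbb C^3$ and let $\cL=PR$. With an
auxiliary copy $A$ of $\mathbb C^3$, formula (2.3) reads
\[
t(u)=\tr_A\cM_A(u),\qquad \cM_A=\cL_{AL}\cdots\cL_{A1}. \tag{2.5}
\]

\begin{lem}
The matrices $t(u)$, $u\in\mathbb C$, have a common orthonormal basis of
eigenvectors, and their operator norms satisfy
\[
\|t(u)\|\le3|\sinh(\la+u)|^L\ \ (\re u=0),\qquad
\|t(u)\|\le3|\sinh u|^L\ \ (\re u=3\la/2).
\]
\end{lem}

{\bf Proof}. From (2.1), $R(u)^*=R(\bar u)$ and
$R(u)R(-u)=\sinh(\la+u)\sinh(\la-u)$. So $\cL(u)/|\sinh(\la+u)|$ is unitary for
imaginary $u$, which gives the first bound.

Let $\cL'$ be the transpose of $\cL$ in its first factor, so that
$t=\tr_A\cL'_{A1}\cdots\cL'_{AL}$. The matrix $\cL'$ multiplies $\ket{ab}$,
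$a\neq b$, by $\sinh u$. On the span of the $\ket{aa}$ it is a circulant with
eigenvalues
\[
\sinh(\la-3v)+2\sinh\la\cosh v=\sinh u\,\frac{\sinh(\la-v)}{\sinh v},
\qquad v=\frac{u+2\pi ik}{3},\quad k=0,1,2 .
\]
The last quotient is unimodular when $\re v=\la/2$. Thus $\cL'(u)/\sinh u$ is
unitary for $\re u=3\la/2$, which gives the second bound.

By (2.2), $X=\cL_{AB}(u-v)$ satisfies $X\cM_A(u)\cM_B(v)=\cM_B(v)\cM_A(u)X$. As
$X$ is generically invertible, $t(u)$ and $t(v)$ commute. For imaginary $v$ the
matrix $\cM(v)^*$ is a multiple of $\cM(v)^{-1}$, so
$\cM_B(v)^*X\cM_A(u)=\cM_A(u)X\cM_B(v)^*$. Let $X''$ and $\cM''_B$ be the
transposes of $X$ and $\cM_B(v)^*$ in the space $B$. Then
$X''\cM_B''\cM_A(u)=\cM_A(u)\cM_B''X''$. The matrix $X''$ is the full transpose
of $\cL'(u-v)$, so it too is generically invertible. Taking traces shows that
$t(v)^*$ commutes with $t(u)$, and by analytic continuation this holds for all
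$u$ and $v$. We thus have a commuting family of normal matrices, and the lemma
follows.
\medskip

Let $E$ be the span of $w_0,w_1,w_2$. Put $K(u)=R_{12}(u)R_{23}(u+\la)$, and let
$K^\perp(u)$ be its compression to a map from $E^\perp\otimes\mathbb C^3$ to
$\mathbb C^3\otimes E^\perp$.

\begin{lem}
We have $K^\perp(0)=0$ and
\[
\big\|t(u)t(u+\la)-\sinh^L(\la+u)\,t(\la-\bar u)^*\big\|\le6\,\|K^\perp(u)\|^L .
\]
\end{lem}

{\bf Proof}. The range of $K(0)=\sinh\la\,R_{23}(\la)$ lies in
$\mathbb C^3\otimes E$, so $K^\perp(0)=0$. Write
$K(w\otimes\ket a)=\sum_b\ket b\otimes K_{ba}w$. The $(\sigma',\sigma)$ entry of
$t(u)t(u+\la)$ is the trace of $K_{\sigma'_L\sigma_L}\cdots K_{\sigma'_1\sigma_1}$.
Put $\beta=\sinh(\la+u)$. Using (2.1) and the identities
$\beta=e^{\pm u}\sinh\la+e^{\mp\la}\sinh u$ and
$\beta\sinh(\la-u)=\sinh^2\la-\sinh^2u$, we find
\[
\begin{aligned}
K(w_a\otimes\ket b)&=\beta\sinh(\la-u)\,\ket b\otimes w_a,\qquad b\ne a,\\
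K(w_a\otimes\ket a)&=\beta\sinh u\,\ket a\otimes w_a
+\beta\sinh\la\sum_{b\ne a}e^{\epsilon(a,b)(\la-u)/3}\,\ket b\otimes w_b .
\end{aligned}
\]
So every $K_{b'b}$ leaves $E$ invariant, and the coefficient of $w_{a'}$ in
$K_{b'b}w_a$ is $\beta\langle b\,a'|R(\la-u)\ket{a\,b'}$. The trace over $E$
therefore gives $\beta^L$ times the transpose of $t(\la-u)$, and this transpose
is $t(\la-\bar u)^*$. What remains is a partial trace, over the six-dimensional
space $E^\perp$, of a product of $L$ operators of norm $\|K^\perp(u)\|$.

\section{A Difference Equation.}
Let $\Sigma$ be the strip $0<\re u<3\la/2$. Lemma 2.1 suggests dividing $t(u)$
by $\kappa(u)^L$, where $\kappa$ is analytic and free of zeros on
$\overline\Sigma$ and
\[
|\kappa(u)|=|\sinh(\la+u)|\ \ (\re u=0),\qquad
|\kappa(u)|=|\sinh u|\ \ (\re u=3\la/2). \tag{3.1}
\]
Put $z=e^{-2u}$ and $p=q^3$, and try
$\kappa=\frac12e^{\la+u/3}(1-qz)e^{\psi(z)}$, with $\psi$ a real Laurent series
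such that $\psi(1/z)=-\psi(z)$. The first condition then holds automatically.
The second becomes the Askey-Wilson equation
\[
(\delta_p\psi)(\zeta)
=2\log\left|\frac{1-p^{1/2}\zeta}{1-qp^{1/2}\zeta}\right|
=-\sum_{m=1}^\infty\frac{p^{m/2}(1-q^m)}{m}(\zeta^m+\zeta^{-m}),\qquad|\zeta|=1 .
\]
Inverting $\delta_p$ coefficient by coefficient, as in \cite{BI}, gives
\[
\psi(z)=\sum_{m=1}^\infty\frac{p^m(1-q^m)}{m(1-p^m)}\,(z^m-z^{-m}).
\]
With $(a;p)_\infty=\prod_{j\ge0}(1-ap^j)$ we are led to define
\[
\kappa(u)=\frac{e^{\la+u/3}}{2}\,
\frac{(qz;p)_\infty(p/z;p)_\infty}{(pz;p)_\infty(qp/z;p)_\infty},
\qquad F(u)=\frac{t(u)}{\kappa(u)^L}. \tag{3.2}
\]
The function $\kappa$ is analytic and nonzero for $-\la<\re u<3\la$.
Cancellation in the products confirms (3.1) and also gives
\[
\kappa(0)=\sinh\la,\qquad
\kappa(u)\kappa(u+\la)=\sinh(\la+u)\,\kappa(\la-u). \tag{3.3}
\]
By (2.4), $F$ has period $i\pi$, $F(0)=S$, and
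\[
F(\la)=\frac{\bT}{W^L},\qquad
W=e^{\la/3}\frac{(q^2;q^3)_\infty^2}{(q;q^3)_\infty(q^3;q^3)_\infty}. \tag{3.4}
\]
Lemma 2.1 and the maximum principle yield
\[
\|F(u)\|\le3,\qquad u\in\overline\Sigma . \tag{3.5}
\]

From now on fix $\la_0>0$ and assume $\la\ge\la_0$. For $|u|\le\la_0/4$ the
norms of $R(u)/\kappa(u)$ and $R(u+\la)/\kappa(u+\la)$ are bounded in terms of
$\la_0$ alone. Indeed, numerator and denominator have order $e^\la$ in the first
quotient and $e^{4\la/3}$ in the second. By Schwarz's lemma there is
$\eta=\eta(\la_0)\in(0,\la_0/4]$ such that
\[
\|R(u)/\kappa(u)-1\|\le\tfrac18,\qquad
\|K^\perp(u)\|\le\tfrac12|\kappa(u)\kappa(u+\la)|,\qquad|u|\le\eta . \tag{3.6}
\]
By an eigenvalue of $F$ we mean the function $f(u)$ belonging to a common
eigenvector. For each eigenvalue, Lemma 2.2 and (3.3) show that
\[
d(u):=f(u)f(u+\la)-\overline{f(\la-\bar u)}
\quad\mbox{satisfies}\quad |d(u)|\le6\cdot2^{-L},\qquad|u|\le\eta . \tag{3.7}
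\]

The function
\[
\Phi(u,u_0)=\frac{\sin(\pi(u-u_0)/3\la)}{\sin(\pi(u+\bar u_0)/3\la)}
\]
maps $\Sigma$ conformally onto the unit disc and vanishes at $u_0$. If
$2\pi u/3\la=x+iy$ and $2\pi u_0/3\la=x_0+iy_0$, then
\[
|\Phi(u,u_0)|^2=\frac{\cosh(y-y_0)-\cos(x-x_0)}{\cosh(y-y_0)-\cos(x+x_0)}. \tag{3.8}
\]
Let $\rho(u)$ be the maximum of $|\Phi(u,u_0)|$ over $\la/2\le\re u_0\le\la$,
$|\operatorname{Im}u_0|\le\pi/2$. Then $\rho<1$ in $\Sigma$, and (3.8) gives
\[
\rho(\la)\le r(\la):=
\left(\frac{2\cosh(\pi^2/3\la)-1}{2\cosh(\pi^2/3\la)+1}\right)^{1/2}
\le r(\la_0)<1 . \tag{3.9}
\]

\begin{lem}
Let $L_k\to\infty$, and let $f_k$ be an eigenvalue of $F$ for size $L_k$ and
parameter $\la_k\ge\la_0$.

{\rm(a)} If $\la_k\to\la<\infty$, a subsequence of $f_k$ converges locally
uniformly in $\Sigma$. Every such limit $f$ is either a constant cube root of
unity or satisfies $|f|\le\rho$.

{\rm(b)} If $\la_k\to\infty$, every limit point of $f_k(\la_k)$ is zero or a
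cube root of unity.
\end{lem}

{\bf Proof}. (a) Limits exist by (3.5). By (3.7) and the identity theorem,
\[
f(u)f(u+\la)=\overline{f(\la-\bar u)},\qquad0<\re u<\la/2 . \tag{3.10}
\]
Suppose $f\not\equiv0$. The formula $f(u)=\overline{f(\la-\bar u)}/f(\la+u)$
continues $f$ meromorphically across $\re u=0$, and shows that $|f|=1$ there.
The formula $f(u+\la)=\overline{f(\la-\bar u)}/f(u)$, near $\re u=\la/2$, does
the same for the other boundary line. Since $f$ is periodic, $|f|\le1$ in
$\Sigma$.

If $f$ has no zeros, it is a unimodular constant, and (3.10) gives $f^3=1$.
Otherwise let $u_1$ be a zero. By (3.10), $\la-\bar u_1$ is a zero if
$\re u_1<\la/2$, and $2\la-\bar u_1$ is a zero if $\re u_1>\la$. In every case,
by periodicity, there is a zero $u_0$ in the rectangle that defines $\rho$.
Schwarz's lemma now gives $|f(u)|\le|\Phi(u,u_0)|$.

(b) We drop the index $k$. As a function of $z$, $f$ is analytic and bounded by
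$3$ on $q^{3/2}\le|z|\le1$. If $\gamma$ is its constant Laurent coefficient,
Cauchy's estimates give $f(u)=\gamma+O(q^{1/4})$ for $\la/4\le\re u\le5\la/4$.

On $0\le\re u\le\la/2$ we have $|d|\le12$, and the mean of $\log|d|$ over a
period is convex in $\re u$. By (3.7) this mean tends to $-\infty$ at $\re u=0$,
hence also at $\re u=\la/4$. So $d\to0$ at suitable points of the latter line.
This gives $\gamma^2-\bar\gamma\to0$, and (b) follows.

\begin{thm}
Let $0<\varepsilon<(1-r(\la_0))/2$. There is $L_0$ such that the following holds
for all $L\ge L_0$ and all $\la\ge\la_0$. The matrix $\bT/W^L$ has exactly one
eigenvalue, counted with multiplicity, within $\varepsilon$ of each cube root of
unity. These three belong to the neutral sector. All other eigenvalues have
modulus less than $r(\la_0)+\varepsilon$.
\end{thm}

{\bf Proof}. By Lemma 3.1 and (3.9), for $L\ge L_0$ and all $\la\ge\la_0$ the
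spectrum lies in the four disjoint open discs just described. Fix such an $L$.
In each sector, the number of eigenvalues in each disc is then independent of
$\la$, by continuity.

Now let $\la\to\infty$. Since $W\sim e^{\la/3}$, the matrix $\bT/W^L$ tends to
the matrix that counts rows with $\chi\equiv1$. In such a row $\sigma_s=s+a$ and
$\sigma'_s=s+a-1$ for some $a\in\mathbb Z/3$. The limit matrix thus permutes
three neutral basis vectors cyclically and annihilates the others. This
completes the proof.
\medskip

As $\bT$ is nonnegative, its spectral radius $\Lambda$ is an eigenvalue. By
Theorem 3.2 it is simple for large $L$, and $\Lambda/W^L\to1$. Let $\Psi\ge0$ be
its unit eigenvector. It is a common eigenvector of the $F(u)$ and their
adjoints, and $S\Psi=\Psi$. Let $f_\Psi$ be the corresponding eigenvalue of $F$.
Lemma 3.1(a) shows that $f_\Psi\to1$ in $\Sigma$, and then (3.7) gives
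\[
f_\Psi(u)\to1\quad\mbox{uniformly for }|u|\le\eta . \tag{3.11}
\]
By Theorem 3.2, eigenvalues from the charged sectors cannot tend to a cube root
of unity. So the restriction $F_{\rm ch}$ of $F$ to these sectors satisfies
\[
\limsup_{L\to\infty}\|F_{\rm ch}(u)\|\le\rho(u),\qquad u\in\Sigma . \tag{3.12}
\]

\section{The Size Of The Loops.}
A normal nonnegative matrix is a direct sum of irreducible and zero blocks. For
large $L$ exactly one block of $\bT$ has spectral radius $\Lambda$, and by
Theorem 3.2 its period is $1$ or $3$. Let $M\to\infty$ through multiples of $3$.
For a matrix $Y$ with nonnegative entries the Perron-Frobenius theorem gives
\[
\lim_{M\to\infty}\frac{\tr(\bT^{M-m}Y)}{\tr\bT^M}
\le\Lambda^{-m}\langle\Psi,Y\Psi\rangle, \tag{4.1}
\]
with equality if $Y\le\bT^m$ entrywise. Hence the random colouring of the torus
converges to a measure $\mu_L$ on the cylinder. Taking $M$ divisible by $L$
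shows that its undirected $0$-loops are also invariant in law under left-right
reflection.

Every torus state $\nu$ is the law of the undirected $0$-loops under a limit
$\mu$ of the $\mu_L$. Limits in $L$ are taken along the corresponding
subsequence. For use in Section 6 we allow the parameter to depend on $L$,
provided that it tends to $\la$. Lemma 3.1 covers this case, so (3.11) and
(3.12) remain valid. The constants $c_0,c_1,c_2$ below are positive and depend
only on $\la_0$.

\begin{lem}
The measure $\mu$ is ergodic under translations.
\end{lem}

{\bf Proof}. Let $g$ be a real local function of the colours between lines $0$
and $m$, with $|g|\le1$. Let $g_k$ be its translate by $(m+k)e^{i\pi/3}$. Then
$\mu_L(gg_k)=\langle\phi',(\bT/\Lambda)^k\phi\rangle$, where
$|\phi|,|\phi'|\le\Psi$ entrywise and
$\langle\Psi,\phi\rangle=\langle\Psi,\phi'\rangle=\mu_L(g)$. On $\Psi^\perp$ the
spectrum of the normal contraction $\bT/\Lambda$ stays away from $1$, uniformly
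in $L$. So $N^{-1}\sum_{k<N}\mu(gg_k)=\mu(g)^2+O(1/N)$, which implies
ergodicity.
\medskip

Write $e\leftrightarrow e'$ if the edges $e,e'$ lie on the same $0$-loop, finite
or infinite. Let $O_s$ be $\ket2\langle1|$ acting at site $s$, where site $0$ is
site $L$. For $\mathbf u=(u_1,\dots,u_N)$ put $\Pi=F(u_1)\cdots F(u_N)$ and
\[
G_L(\mathbf u)=\langle O_0\Psi,\Pi\,O_1\Psi\rangle,\qquad
\tilde G_L(\mathbf u)=\langle O_0^*\Psi,\Pi\,O_1^*\Psi\rangle .
\]
Inner products are linear in the second argument. Note that $O_1\Psi$ and
$O_1^*\Psi$ lie in charged sectors.

\begin{lem}
Let $e$ be site $1$ of line $0$ and let $e'$ be site $-j$ of line $m$, where
$j,m\ge0$. If $\mathbf u$ consists of $j$ zeros and $m$ copies of $\la$, then
\[
\nu(e\leftrightarrow e')\le\frac n2\,
\liminf_{L\to\infty}\big(G_L(\mathbf u)+\tilde G_L(\mathbf u)\big).
\]
\end{lem}

{\bf Proof}. On the torus, $\tr(\bT^{M-m}O_{-j}^*\bT^mO_1)$ is the total weight
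of the colourings in which the colour switches between $1$ and $2$ at the
midpoints of $e$ and $e'$, so that $e$ is a source and $e'$ is a sink for the
directed $0$-loops. Interchanging $O$ and $O^*$ interchanges the source and the
sink.

Take a loop configuration in which one loop contains both $e$ and $e'$. Directing
both of its arcs from $e$ to $e'$ gives terms of the first trace, and directing
both from $e'$ to $e$ gives terms of the second. The two weights of this loop
are reciprocal, so their sum is at least $2$, while its weight in Definition 1.1
is at most $n$. Summation over the directions of the other loops gives them their
usual weights. Hence on the torus the probability of $e\leftrightarrow e'$ is at
most $n/2$ times the sum of the two traces, divided by $\tr\bT^M$.

The event $e\leftrightarrow e'$ is an increasing union of local events, so the
bound survives both limits. Now apply (4.1), $\Lambda/W^L\to1$ and
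$O_{-j}\Psi=S^{-j}O_0\Psi$.
\medskip

Lemma 4.2 and (3.12) already give decay in $m$. To obtain decay in $j$ we
continue $G_L$ across the segment $J=[-i\eta,i\eta]$.

\begin{lem}
Fix $N$. Along a subsequence, $G_L$ and $\overline{\tilde G_L}$ converge
uniformly on $J^N$ to the same function.
\end{lem}

{\bf Proof}. For $u\in J$ the matrix $V=\cL(u)/\kappa(u)$ is unitary, and
$\|V-P\|\le1/8$ by (3.6). If $X$ acts only on $A$ and the sites $1,\dots,s-1$,
then
\[
V_{As}XV_{As}^*=P_{As}XP_{As}+X',\qquad\|X'\|\le\|X\|/4 . \tag{4.2}
\]
The first term on the right acts only on the sites $1,\dots,s$, so it commutes
with $V_{As'}$ for $s'>s$.

Let $Y$ act on the sites $1,\dots,b$, and conjugate it successively by
$V_{A1},\dots,V_{AL}$. Apply (4.2) at $s=b+1$, and then to the successive
remainders at $s=b+2,\dots,b+k$. The outcome is $Y'+X$, where $Y'$ acts only on
the sites $1,\dots,b+k$, $\|Y'\|\le2\|Y\|$ and $\|X\|\le4^{-k}\|Y\|$. The map
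$Y\mapsto Y'$ is linear, commutes with adjoints, and depends continuously on $u$
and $\la$ and not otherwise on $L$. Multiplying on the right by
$V_{AL}\cdots V_{A1}$ and taking the trace over $A$, we obtain
\[
\|F(u)Y-Y'F(u)\|\le3\cdot4^{-k}\|Y\| .
\]
After $N$ such steps we have an operator $Y(\mathbf u)$ on the sites
$1,\dots,1+Nk$ with
\[
\|\Pi O_1-Y(\mathbf u)\Pi\|+\|\Pi O_1^*-Y(\mathbf u)^*\Pi\|\le C_N4^{-k}.
\]
By (3.11), up to errors of at most $C_N4^{-k}+o(1)$ we have
\[
G_L=\langle\Psi,O_0^*Y(\mathbf u)\Psi\rangle,\qquad
\overline{\tilde G_L}=\langle\Psi,Y(\mathbf u)O_0^*\Psi\rangle .
\]
The right-hand sides are equal once $L>1+Nk$, because $Y(\mathbf u)$ does not
act at site $0$. For fixed $k$ they are bounded and equicontinuous in
$\mathbf u$. Since $k$ is arbitrary, the Arzel\`a-Ascoli theorem and a diagonal
argument finish the proof.

\begin{thm}
Let $n>2$ and let $\nu$ be a torus state. Then almost surely all loops are
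finite, and {\rm(1.2)} holds with positive constants $C,c$ depending only on
$n$. If the vertical edges $e,e'$ are $m$ lines apart and their midpoints are at
distance $D$, then
\[
\nu(e\leftrightarrow e')\le n\,r(\la)^m,\qquad
\nu(e\leftrightarrow e')\le n\,e^{-c_0(D-1)/\la^2}. \tag{4.3}
\]
\end{thm}

{\bf Proof}. We may assume $e\ne e'$. After a translation, a reflection and
possibly an interchange of $e$ and $e'$, the edges are as in Lemma 4.2, and
$N=j+m\ge D-1$. The first bound follows from that lemma, (3.9) and (3.12).

For the second, pass to the subsequence of Lemma 4.3 and fix $v\in J/2$. Let
$g_L(w)$ and $\tilde g_L(w)$ be the values of $G_L$ and $\tilde G_L$ when
$\mathbf u$ consists of $j$ copies of $w$ and $m$ copies of $v+w$. These
functions are bounded by $3^N$ on $\overline\Sigma$ and converge uniformly on
$J/2$. By the two-constants theorem they converge locally uniformly on
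$\{|w|<\eta/2,\ \re w\ge0\}$. The limits $g,\tilde g$ are complex conjugates on
the diameter. So $\overline{\tilde g(-\bar w)}$ continues $g$ analytically to
the disc $|w|<\eta/2$.

By (3.12), $|g|\le1$ in this disc. On the arc $|w|=\eta/4$, $|\arg w|\le\pi/4$,
formulas (3.12) and (3.8) give
\[
|g(w)|\le\rho(w)^j\rho(v+w)^m\le e^{-4c_1N/\la}.
\]
Since $\log|g|$ is subharmonic, $|g(0)|=|\tilde g(0)|\le e^{-c_1N/\la}$.

Now let $v$ vary in $\overline\Sigma$, and let $\mathbf u$ consist of $j$ zeros
and $m$ copies of $v$. As before, $G_L$ and $\tilde G_L$ converge to analytic
functions of $v\in\Sigma$ which are continuous up to the interior of $J$. These
limits are bounded by $1$, and we have just shown that they are bounded by
$e^{-c_1N/\la}$ on $J/2$. The harmonic measure of $J/2$ in $\Sigma$, seen from
the point $\la$, is at least $c_2/\la$. The two-constants theorem and Lemma 4.2
give the second bound with $c_0=c_1c_2$.

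This bound is summable over $e'$. So an infinite $0$-loop almost surely has
finitely many vertical edges, and it ends in a horizontal zigzag. The vertical
edges attached to this zigzag contain a half-line of sites of colour $0$. By
horizontal stationarity the whole line almost surely has colour $0$. This forces
the neighbouring lines, and hence all lines, to have colour $0$. The last event
is translation invariant and has probability at most $1/3$, so by Lemma 4.1 it
is null. Thus all loops are finite.

Finally, a finite loop stays within distance $1$ of the convex hull of the
midpoints of its vertical edges. If it has diameter at least $k$ and borders or
surrounds a given face, it therefore contains two vertical edges at some
distance $D\ge k-2$, both within distance $D+3$ of that face. For $k\geq4$ the
probability in (1.2) is thus at most an absolute constant times
\[
n\sum_{s\ge k-3}s^4e^{-c_0(s-1)/\la^2}, \tag{4.4}
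\]
and the proof is complete.
\medskip

By the cyclic symmetry of $\mu$, Theorem 4.4 applies to all three families of
loops. In particular only finitely many loops surround a face $v$. Let $h_a(v)$
be the number of counterclockwise $a$-loops around $v$ minus the number of
clockwise ones.

Cross an edge of colour $b$ from right to left, as seen from its up vertex
looking towards its down vertex. Then $h_{b-1}$ increases by $1$, $h_{b+1}$
decreases by $1$, $h_b$ is unchanged, and the type of the face increases by $1$.
Hence
\[
\ell=h_0(v)+h_1(v)+h_2(v),\qquad
\tau=h_1(v)-h_2(v)-{\rm type}(v)\ \bmod 3 \tag{4.5}
\]
do not depend on $v$. Changing finitely many colours affects only loops in a
bounded region. Taking $v$ far away, we see that it changes neither $\ell$ nor
$\tau$.

\begin{thm}
Let $n>2$. Every torus state has the form $\nu=(\nu_0+\nu_1+\nu_2)/3$, where the
$\nu_a$ are mutually singular Gibbs measures. Each is invariant and ergodic
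under the translations that preserve types, and the other translations permute
them cyclically.
\end{thm}

{\bf Proof}. Fix a finite set of edges. The set of vertices on the loops through
their endpoints is determined by the configuration off these edges. On the local
event that it lies in a given ball, the Gibbs rule holds on all large tori. Since
all loops are finite, $\nu$ is a Gibbs measure. For the same reason, given the
undirected $0$-loops $\omega$, their directions under $\mu$ are independent,
each being counterclockwise with probability $e^\la/n$.

Given $\omega$, the variable $\tau$ is a tail function of these directions. By
Kolmogorov's law it is almost surely a function $\tau(\omega)$. If $\omega$ and
$\omega'$ differ in finitely many edges, we may direct their common loops alike,
and so $\tau(\omega)=\tau(\omega')$. Conditioning on $\tau$ therefore preserves
the Gibbs property.

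Translation by $1$ shifts $\tau$ by a unit. So $\tau$ is uniform on
$\mathbb Z/3$, and we may take $\nu_a=\nu(\,\cdot\mid\tau=a)$. If an event
contained in $\{\tau=a\}$ is invariant under the translations that preserve
types, the union of its three translates is invariant under all translations.
The ergodicity of $\nu_a$ thus follows from Lemma 4.1.

\section{Remarks.}
The colouring representation and the product $W$ in (3.4) are due to Baxter
\cite{Ba1}; see also \cite{BSY}. The link with the matrix (2.1) is due to
Reshetikhin \cite{Re}, and $(h_0,h_1,h_2)$ is a version of the height function
in \cite{KGN}. Lemma 2.2 is an instance of fusion \cite{KRS}.

Equations like (3.10) belong to the inversion relation method of Stroganov
\cite{St} and Baxter \cite{Ba2}, which Kl\"umper, Schadschneider and Zittartz
\cite{KSZ} applied to excited eigenvalues. In that method the existence and
analyticity of the limits are assumed. Here they follow from (3.5), which is why
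the exact solution of (3.1) is needed. The passage from a gap and locality to
spatial decay follows the pattern of the clustering theorems in \cite{HK},
\cite{NS}, with Lemma 4.3 in place of a Lieb-Robinson bound.

The square lattice counterpart of Theorems 4.4 and 4.5 is the discontinuity of
the random-cluster transition for cluster weight greater than $4$, \cite{DGHMT},
\cite{RS}; see also \cite{GP}. Those proofs use positive association. For the
opposite behaviour of the loop $O(n)$ model, in part of the range $n\le2$, see
\cite{GHZ}.

As $n\downarrow2$ the first bound in (4.3) shows that the correlation length
across the lines is $O(e^{\pi^2/3\la})$. We do not prove a matching lower bound.
Our theorems concern $x=\infty$, the boundary condition of Definition 1.1 and
the diameters of loops. For large $n$, \cite{DPSS} also treats finite $x$,
planar domains and the lengths of loops, and we do not extend those statements.
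Nor do we show that the torus state is unique. The next section shows, however,
that all torus states give the same law to the number of loops around a face.

\section{The Number Of Loops Around A Face.}
By Lemma 4.1 the integer $\ell$ in (4.5) is almost surely constant. We first
determine it.

\begin{lem}
We have $\ell=1$.
\end{lem}

{\bf Proof}. First let $\la$ be large. The function $L^{-1}\log\Lambda$ is
convex in $\la$ and tends to $\log W$. Its derivative is
$\mu_L(\chi(y)+\chi(y'))/6$, with $y$ an up vertex and $y'$ a down vertex. Since
$(\log W)'=1/3+O(q)$, each vertex has $\chi=-1$ with $\mu$-probability $O(q)$.

So with probability $1-O(q\la^8)$ we have $\chi\equiv1$ within distance $\la^4$
of the face $0$. In that case all loops near $0$ are counterclockwise hexagons,
and exactly one of them surrounds $0$. Any other loop around $0$ has diameter at
least $\la^4$. By (4.4) the probability of such a loop tends to zero as
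$\la\to\infty$. Hence $\ell=1$ for every limit $\mu$ when $\la$ is large.

Now fix such a large value $\la_1>\la_0$. Let $\ell_k$ be the contribution to
$h_0(0)+h_1(0)+h_2(0)$ from the loops of diameter less than $k$. This is a local
function. By (4.4) we can choose $k$ so that $\mu(\ell_k\ne\ell)<1/4$ for every
limit $\mu$ of measures $\mu_L$ whose parameters converge in $[\la_0,\la_1]$.
Then $\mu(\ell_k=1)>3/4$ if $\ell=1$, and $\mu(\ell_k=1)<1/4$ otherwise.

By compactness, for large $L$ the function $\la\mapsto\mu_L(\ell_k=1)$ omits the
value $1/2$ on $[\la_0,\la_1]$. It is continuous because $\Lambda$ is simple,
and it exceeds $1/2$ at $\la_1$. So it exceeds $1/2$ on the whole interval,
which proves the lemma.
\medskip

Let $T_k(\cos\theta)=\cos k\theta$ be the Chebyshev polynomials, and for
$a\in\mathbb Z/3$ put
\[
\Theta_a(x)=\sum_{\substack{k,j\in\mathbb Z,\ k+j\ {\rm odd}\\ j\equiv a\bmod3}}
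q^{(3k^2+j^2)/4}\,T_{|k|}(x).
\]

\begin{thm}
Let $n>2$, and let $N(v)$ be the number of loops around a face $v$ of type $a$.
Under the measure $\nu_0$ of Theorem 4.5,
\[
\sum_{s=0}^\infty\nu_0(N(v)=s)\left(\frac{2x}{n}\right)^{s}
=\frac{\Theta_a(x)}{\Theta_a(n/2)},\qquad|x|\le n/2 .
\]
In particular $\nu_0(N(v)=0)=\Theta_a(0)/\Theta_a(n/2)$.
\end{thm}

{\bf Proof}. Let $Q(\mathbf m)$ be the probability, under
$\mu(\,\cdot\mid\tau=0)$, that $(h_0,h_1,h_2)(v)=\mathbf m$. By (4.5) and Lemma
6.1, $Q$ is supported on
\[
\{\mathbf m\in\mathbb Z^3:\ m_0+m_1+m_2=1,\ m_1-m_2\equiv a\bmod3\}. \tag{6.1}
\]
Reverse all the $b$-loops around $v$. This involution multiplies the measure by
$q^{h_b(v)}$, preserves $\ell$ and $\tau$, and changes the sign of $h_b(v)$. The
increments of $h_{b+1}-h_{b+2}$ depend only on which edges have colour $b$, and
its values far away are unchanged. So $h_{b+1}-h_{b+2}$ is unchanged at $v$.
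Therefore
\[
Q(s_b\mathbf m)=q^{m_b}Q(\mathbf m),
\]
where $s_b$ replaces $m_b$ by $-m_b$ and adds $m_b$ to the other two
coordinates.

The maps $s_b$ preserve the set (6.1), and on it
$|s_b\mathbf m|^2=|\mathbf m|^2+2m_b$. So $Q(\mathbf m)q^{-|\mathbf m|^2/2}$ is
invariant under each $s_b$. If $m_b<0$, then $s_b$ lowers $|\mathbf m|^2$. Hence
every point of (6.1) can be moved to the only point of that set with nonnegative
coordinates. It follows that $Q(\mathbf m)$ is proportional to
$q^{|\mathbf m|^2/2}$ on (6.1).

Averaging over the directions of the $0$-loops around $v$ gives
\[
\sum_{\mathbf m}Q(\mathbf m)\,(q^{1/2}e^{i\theta})^{m_0}
=\sum_{s=0}^\infty\nu_0(N(v)=s)\left(\frac{2\cos\theta}{n}\right)^{s}.
\]
With $k=m_0$ and $j=m_1-m_2$ we have $|\mathbf m|^2+m_0=(3k^2+j^2+1)/2$. The
left-hand side is thus a constant multiple of $\Theta_a(\cos\theta)$. The
identity extends analytically to $|x|<n/2$ and by continuity to $|x|\le n/2$.
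Setting $x=n/2$ determines the constant and completes the proof.

\noindent{\bf Note on Section 6}. Gaussian laws like the law $Q$ above are what
the corner transfer matrix method predicts for vertex models of this kind,
\cite{Ba2}, \cite{Ko}. The corresponding exact formulas on the square lattice
are the subject of the recent preprint \cite{BF}, which is not used here.

\end{document}
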